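\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lem}{Lemma}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{thm}[lem]{Theorem}

\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\pos}{\operatorname{pos}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\sX}{{\mathsf X}}
\newcommand{\sY}{{\mathsf Y}}

\begin{document}
\title[Profinite completions, amenability and property (T)]{Profinite completions, amenability and property (T) for finitely presented groups}
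\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that finite quotients cannot tell an infinite amenable group from a Kazhdan group, even among finitely presented groups. We construct an infinite finitely presented residually finite group with property (T) and a finitely presented amenable subgroup whose inclusion induces an isomorphism of profinite completions. This answers a question of Kionke and Schesler, with finitely presented groups.
\end{abstract}
\maketitle

\section{Introduction}
A property of finitely generated residually finite groups is \emph{profinite} if it depends only on the profinite completion. Aka \cite{Aka} proved that property (T) is not profinite. One may ask how far from property (T) a group can be while having the completion of a Kazhdan group. One may also ask for a \emph{Grothendieck pair}, that is, for the isomorphism of completions to be induced by a proper inclusion.

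Aka's groups are arithmetic, hence finitely presented, but the one without (T) still contains free subgroups and has property $(\tau)$. Later work showed that property FA and other fixed point properties are not profinite \cite{CLRS,Bri,FF}, and that amenability is not profinite \cite{KS1}. Kionke and Schesler \cite{KS2} then found a Grothendieck pair of finitely generated groups in which the subgroup is amenable and the ambient group has $(\tau)$. They asked whether $(\tau)$ can be replaced by (T) \cite[Question 10.4]{KS2}. In a related direction, Ershov--Jaikin-Zapirain and Kassabov disproved a conjecture of Lubotzky and Weiss \cite{LW} by finding an infinite compact group with finitely generated dense subgroups, one amenable and one Kazhdan (see \cite{EJ,Mim}). We answer the question of Kionke and Schesler, and we do so with both groups finitely presented, as in Grothendieck's original problem \cite{BG}.

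\begin{thm}\label{thm:main}
Let $p\geq 11$ be a prime and let $K=\prod_{k\geq1}\SL_{2000p^{2k}}(\bF_2)$. There are subgroups $A<\Gamma<K$ such that:
\begin{enumerate}
\item $A$ and $\Gamma$ are finitely presented;
\item $A$ is amenable and $\Gamma$ has property (T);
\item the inclusions induce isomorphisms $\widehat A\cong\widehat\Gamma\cong K$.
\end{enumerate}
\end{thm}

In particular, the Lubotzky--Weiss conjecture fails for finitely presented groups. The inclusion cannot go the other way, since an amenable group has no infinite Kazhdan subgroup.

The idea is as follows. We colour a sequence of finite squares in a self-similar way that is enforced by local rules. The operators on the squares that are defined by local rules form a finitely presented ring $R$, and $\Gamma$ is an elementary group over $R$. The elements of $A$ are permutation matrices in the interior of the squares, upper triangular along one side, lower triangular along another, and arbitrary near the corner where these sides meet. The corner gives $A$ the same finite quotients as $\Gamma$. Amenability holds because there are only $O(r^2)$ patterns of radius $r$. Relations are analysed by cutting the squares along a large grid.

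Several ideas come from earlier work. Dense subgroups whose completion is a product of finite simple groups were constructed in \cite{KN}. The colouring by last non-zero digits along lines of several slopes is modelled on Greenfeld and Tao \cite{GT}. Our treatment of the permutation part of $A$ follows, in outline, OpenAI's finitely presented simple amenable group \cite{OAI}. There too a plane is cut along several families of lines, amenability comes from noise correlated over many scales, and relations are propagated using spare layers. We use no result of \cite{OAI}. Our towers are Nekrashevych's multisections \cite{Nek}, and the almost commuting operators of Lemma \ref{lem:amenable} are in the spirit of \cite{Voi}. A link between low complexity and amenability of full groups appears in \cite{MB}.

In \S2 we define the two groups and prove the lemmas on colourings, relations and amenability. In \S3 we show that $A$ is finitely presented. Theorem \ref{thm:main} is proved in \S4.

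\section{Preliminaries}
We use the following known results. Rings are associative and unital, and $[a,b]=aba^{-1}b^{-1}$.
\begin{itemize}
\item If a ring $R$ is finitely generated and $n\geq3$, the elementary group $E_n(R)$ has property (T) \cite[Theorem 1.1]{EJ}.
\item If $R$ is finitely presented and $n\geq4$, the Steinberg group $\St_n(R)$ is finitely presented \cite{KM}.
\item If $R$ is a finite product of matrix algebras over $\bF_2$ and $n\geq5$, then $\St_n(R)\to\GL_n(R)$ is an isomorphism. This follows from $K_2(\bF_2)=0$ and injective stability \cite{Mil,vdK,ST}. Also $H_2(\SL_n(\bF_2))=0$ for $n\geq5$ \cite{Mil}.
\end{itemize}
The letter $C$ denotes constants, which may change from line to line.

\subsection{Coloured squares}
For $t$ in $\bZ_p$ or in $\bZ/p^k$, let $c(t)\in\bF_p$ be the last non-zero digit of $t$ in base $p$, and let $c(0)=0$. Put
$$Q_k=(\bZ/p^k)^2,\qquad \Omega=\bigsqcup_{k\geq1}Q_k,$$
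with coordinates $x,y$. Let $W_1$ be the infinite dihedral group generated by $x\mapsto-x$ and $x\mapsto2-x$, and let $W_2$ be the same group acting on $y$. Let $T$ be the set of these four generators of $W=W_1\times W_2$, and $|w|$ the word length. The group $W$ contains the translations by $2\bZ^2$.

The Schreier graph of $W_1$ on $\bZ/p^k$ is the path $0,2,-2,4,-4,\dots,1$, with a loop at each end. So the Schreier graph of $W$ on $Q_k$ is a square grid. Distances, rectangles and sides always refer to this grid. We put
$$\Omega_0=\Omega,\quad\Omega_1=\{x=0\},\quad\Omega_2=\{y=0\},\quad\Omega_3=\Omega_1\cap\Omega_2 .$$
Thus $\Omega_1$ and $\Omega_2$ consist of two adjacent sides of each square, and $\Omega_3$ of the origins.

Let $(\ell,m)$ run over the four pairs $(x,y)$, $(y,x)$, $(x+y,x)$, $(x-y,x)$. We call the four forms $\ell$ \emph{basic}. Let $\Lambda$ be the set of the twenty primitive linear forms
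$$\lambda=\ell+ipm,\qquad -2\leq i\leq2 .$$
The determinant of two different forms of $\Lambda$ is not divisible by $p^2$. The two coordinate reflections permute $\Lambda$ up to sign.

A \emph{line} is a pair $(\lambda,a)\in\Lambda\times\bZ$. It passes through $v\in\bZ^2$ if $\lambda(v)=a$. A \emph{configuration} $F$ gives each line a value $F_\lambda(a)\in\bF_p$. Its \emph{$r$-type} is its restriction to $|a|\leq r$, and its translate by $v$ is $F_\lambda(a+\lambda(v))$. A point $z\in\Omega$ has the configuration
$$F^z_\lambda(a)=c(\lambda(z)+a),$$
and the $r$-type of $z$ is that of $F^z$. Let $\cB_r$ be the finite Boolean algebra of subsets of $\Omega$ defined by $r$-types, and let $\cB=\bigcup_r\cB_r$. It is generated by the sets $\{z:F^z_\lambda(a)=\gamma\}$. Since $c(-t)=-c(t)$, the group $W$ permutes the triples $(\lambda,a,\gamma)$ compatibly with its action on these sets. There are finitely many orbits, and the stabilizers are finitely generated.

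\begin{lem}\label{lem:types}
\begin{enumerate}
\item[(a)] For $x\in\bZ/p^k$, the values $c(x+a)$, $0\leq a<p^j$, determine $\min(k,j)$ and $x$ modulo $p^{\min(k,j)}$. In particular, $\cB$ contains all finite sets.
\item[(b)] The $(r+C|w|)$-type of $z$ determines the $r$-type of $wz$, and whether $wz=z$. Different points at distance at most $d$ have different $Cd$-types.
\item[(c)] For each $C'$, the number of $C'p^j$-types in a residue class modulo $p^j$ in $\bigsqcup_{k\geq j}Q_k$ is bounded independently of $j$.
\item[(d)] If $w$ fixes $U\in\cB$ pointwise, then $U$ has a finite partition in $\cB$ such that, for each part, $w$ is a product of conjugates of elements of $T$ fixing that part pointwise.
\end{enumerate}
\end{lem}
\begin{proof}
(a) Suppose that $i<j$, $i\leq k$, and that $x$ is known modulo $p^i$. Take $0\leq a<p^i$ with $p^i\mid x+a$. The values $c(x+a+p^ib)$, $0\leq b<p$, all vanish if $k=i$. Otherwise they equal $\xi+b$ with one exception, where $\xi$ is the next digit of $x+a$.

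(b) We have $F^{wz}_\lambda(a)=\pm F^z_{\lambda'}(\pm a+b)$ with $|b|\leq C|w|$. On a coordinate, $w$ acts as $x\mapsto x+2a$ or $x\mapsto2a-x$, with $|a|\leq|w|$. In the first case apply (a) with the least $j$ such that $p^j>|2a|$. In the second case $c(x-a)$ changes sign, and it vanishes exactly when $x$ is fixed.

(c) After a translation we may take the zero class, so $z=p^jz'$ with $z'\in(\bZ/p^{k-j})^2$. Then $F_\lambda^z(a)=c(a)$ if $p^j\nmid a$, and $F^z_\lambda(p^ja)=c(\lambda(z')+a)$.

(d) Treat the two components of $w$ separately. Each traces a closed walk in a path with loops. So it is a product of conjugates $u^{-1}tu$ fixing the given point, with $t\in T$ and $|u|\leq|w|$. The fixed sets of these finitely many conjugates lie in $\cB$.
\end{proof}

Call $F$ \emph{locally legal} if the $(p+1)$-type of every translate of $F$ occurs in $\Omega$.

\begin{lem}\label{lem:realize}
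There is a constant $C_0$ with the following property. Let $F$ be locally legal, $r\geq1$, $p^j>C_0r$ and $z\in\bZ^2$. Suppose that $F_\lambda(a)=c(\lambda(z)+a)$ whenever $p^j\nmid\lambda(z)+a$. Then the $r$-type of $F$ occurs in some $Q_k$ with $k\leq j+C_0$.

Consequently, every $r$-type that occurs in $\Omega$ occurs in some $Q_k$ with $p^k\leq Cr$, and there are at most $Cr^2$ such types.
\end{lem}
\begin{proof}
Consider only lines with $|a|\leq r$, and call such a line critical if $p^j\mid\lambda(z)+a$. There is at most one critical line for each $\lambda$. If there is at most one in all, choose $z'\in Q_{j+1}$ congruent to $z$ modulo $p^j$, with $\lambda(z')+a=p^jF_\lambda(a)$ for the critical line. It has the required type.

Otherwise, let $\zeta\in\bQ^2$ be the common zero of $\lambda+a$ for two critical lines, and let $\Delta$ be the determinant of the two forms. Then $\Delta\zeta$ is an integer vector of size $O(r)$, and $\zeta\equiv z$ modulo $p^{j-1}$ in $\bZ_p^2$. For each line $(\mu,b)$, the integer $\Delta(\mu(\zeta)+b)$ is $O(r)$. So if $C_0$ is large, $\mu(\zeta)+b$ is either zero or not divisible by $p^{j-1}$. In the latter case $F_\mu(b)=c(\mu(\zeta)+b)$.

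Choose $v\in\bZ^2$ nearest to $-\zeta$. The $(p+1)$-type of the translate of $F$ by $v$ is that of some $z_1\in Q_h$. We can take $h\leq C_0$, as there are finitely many such types. If $\mu(\zeta)+b=0$, then $|b-\mu(v)|\leq p+1$, so $F_\mu(b)=c(\mu(z_1-v-\zeta))$. Hence $\zeta+p^j(z_1-v-\zeta)\in Q_{h+j}$ has the required type.

For the last statement, apply this to the configuration of a point of $Q_k$ with $k\geq j$, where $j$ is least possible.
\end{proof}

\subsection{Finitely many relations determine the colouring}
We attach to $z\in Q_k$ a \emph{state} $(s,u)\in\bF_p^2\times(\bF_p\cup\{\infty\})$. The origin has state $(0,\infty)$. Otherwise write $z=p^jz'$ with $z'\not\equiv0$ modulo $p$, and let $s=z'\bmod p$. At most one basic form $\ell$ kills $s$. If there is one and $j<k-1$, let $u=\ell(z')/p\bmod p$. In all other cases let $u=\infty$. The value $c(\lambda(z))$, for $\lambda=\ell+ipm$, obeys these rules:
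\begin{enumerate}
\item[(R1)] if $\ell(s)\neq0$, it is $\ell(s)$;
\item[(R2)] if $\ell(s)=0$ and $u=\infty$, it is $0$;
\item[(R3)] if $\ell(s)=0$, $u\neq\infty$ and $u+im(s)\neq0$, it is $u+im(s)$.
\end{enumerate}

\emph{Any nineteen of the twenty values $c(\lambda(z))$ determine the state.} Indeed, they all vanish only if $s=0$. Otherwise choose one available form over each basic form. At least three of the four values equal $\ell(s)$, and this determines $s$. If $\ell(s)=0$, at least four forms over $\ell$ are available. Their values all vanish if $u=\infty$. Otherwise at least three of them are non-zero and equal to $u+im(s)$, and this determines $u$.

\begin{lem}\label{lem:hierarchy}
Let $F$ be a configuration. Suppose that each $v\in\bZ^2$ has a state $(s_v,u_v)$ for which the values $F_\lambda(\lambda(v))$ obey (R1)--(R3). Suppose also that, for some $z_1\in\bZ^2$, we have $s_v=z_1+v\bmod p$ whenever the right side is non-zero. Call a line \emph{forced} if a rule at one of its points prescribes its value.

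Then, for each $\lambda$, at most one line $(\lambda,a)$ is not forced. Moreover, either $F=F^z$ for some $z\in\Omega$, or for every $j$ there is $z_j\in\bZ^2$ with $F_\lambda(a)=c(\lambda(z_j)+a)$ whenever $p^j\nmid\lambda(z_j)+a$.
\end{lem}
\begin{proof}
For $0\neq z\in\bZ^2$, let $s(z)$ be the reduction modulo $p$ of $z/p^i$, where $p^i$ is the largest power of $p$ dividing $z$. Suppose that we have found $z_j$ with
\begin{equation}\label{eq:level}
s_v=s(z_j+v)\quad\text{whenever } z_j+v\notin p^j\bZ^2 .
\end{equation}
This holds for $j=1$. On a line $(\lambda,a)$ there is a point $v$ with $z_j+v=(\lambda(z_j)+a)e$, where $e\in\bZ^2$ and $\lambda(e)=1$. So if $p^j\nmid\lambda(z_j)+a$, rule (R1) forces the value $c(\lambda(z_j)+a)$. It is therefore enough to show that either $F=F^z$ with all lines forced, or \eqref{eq:level} holds for $j+1$. We translate so that $z_j=0$, and put $f_\lambda(t)=F_\lambda(p^jt)$.

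We first show that, for each basic $\ell$, either $f_\ell=0$, or there is $\xi_\ell\in\bF_p$ with $f_\ell(t)=t+\xi_\ell$ whenever $t+\xi_\ell\neq0$. Define subsets of $\bF_p$ by
$$P(t)=\{-t,\ f_\ell(t)-t\},\qquad P'(t)=\{-t,\ f_{\ell+pm}(t)-t\}.$$
Let $t\not\equiv t'$ modulo $p$. Consider the point $v$ with $\ell(v)=p^jt$ and $m(v)=p^{j-1}(t'-t)$. By \eqref{eq:level}, $\ell(s_v)=0$ and $m(s_v)=t'-t$. If $u_v=\infty$, then $f_\ell(t)=f_{\ell+pm}(t')=0$. Otherwise $u_v-t\in P(t)\cap P'(t')$, by (R3).

Now suppose that $f_\ell(t_0)\neq0$. Given $t_1,t_2,t_3$, choose $t'$ with $-t'$ outside $P(t_0)\cup\dots\cup P(t_3)$. This is possible as $p>8$. The set $P'(t')$ meets $P(t_0)$, so $f_{\ell+pm}(t')\neq0$. Hence it meets all three $P(t_i)$, necessarily in $f_{\ell+pm}(t')-t'$. So any three sets $P(t)$ have a common element. As they have at most two elements each, they all have a common element $\xi_\ell$, as required.

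Write $s'_v=s_{p^jv}$. Suppose that some $f_\ell$ is zero. By (R1), $\ell(s'_v)=0$ for all $v$. So $f_{\ell'}(\ell'(v))=\ell'(s'_v)$ for each other basic form $\ell'$. For two such forms, $f_{\ell'}(\ell'(v))$ is therefore a fixed multiple of $f_{\ell''}(\ell''(v))$. Taking $v\in\ker\ell''$ shows that $f_{\ell'}$ is constant on $2\bZ$, so it is zero by the dichotomy above. Thus $s'_v=0$ for all $v$, and (R2) forces every $f_\lambda$ to vanish. Then $F$ is the configuration of the origin of $Q_j$, and all lines are forced.

Suppose instead that all four $\xi_\ell$ are defined. Call $v$ generic if $\ell(v)+\xi_\ell\neq0$ for all basic $\ell$. For generic $v$ we have $s'_v\neq0$, and $\ell(s'_v-v)=\xi_\ell$ for at least three basic forms. Hence $\zeta=s'_v-v\in\bF_p^2$ does not depend on the generic $v$. Given $\ell$, choose a generic $v$ with $\ell(v+\zeta)\neq0$. This is possible because five affine lines do not cover $\bF_p^2$. Then (R1) gives $\xi_\ell=\ell(\zeta)$.

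Finally, let $v+\zeta\neq0$ in $\bF_p^2$. At least three basic forms satisfy $f_\ell(\ell(v))=\ell(v+\zeta)\neq0$. So $s'_v\neq0$, and at least two of these forms satisfy $\ell(s'_v)=\ell(v+\zeta)$. Thus $s'_v=v+\zeta$, which is \eqref{eq:level} with $z_{j+1}=p^j\zeta$.
\end{proof}

In a ring or group given by finitely many relations, we do not know in advance that distant colours commute. To handle this we use a variant of the partial Boolean algebras of \cite{KSp}. An \emph{event system} is a set $\cE$ with a reflexive symmetric relation called compatibility, elements $0$ and $1$, a complement $e\mapsto e^c$, and a meet for compatible pairs, such that:
\begin{enumerate}
\item[(E1)] every finite pairwise compatible set lies in a finite pairwise compatible set which is a Boolean algebra under these operations;
\item[(E2)] if $a\leq e$ and $b\leq e^c$, then $a$ and $b$ are compatible.
\end{enumerate}
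Here $a\leq e$ means that $a$ and $e$ are compatible with meet $a$. The idempotents of a ring, with commutation as compatibility, are an example.

\begin{lem}\label{lem:boolean}
There is $r_0\geq 2p$ with the following property. Let $W$ act on an event system $\cE$, and let $\theta$ be an equivariant map from the triples $(\lambda,a,\gamma)$ to $\cE$. If the restriction of $\theta$ to $|a|\leq r_0$ defines a Boolean homomorphism $\cB_{r_0}\to\cE$, then $\theta$ defines a Boolean homomorphism $\cB\to\cE$.
\end{lem}
\begin{proof}
By equivariance, $\theta$ defines a homomorphism on each $w\cB_{r_0}$. So, for large $r_0$, it respects the Boolean relations among the members of any prescribed finite family of sets, and of its $W$-translates. In particular, each line gives a partition of $1$ into $p$ events. Each $v\in\bZ^2$ gives a partition into state events, which are expressed through the lines passing through $v$. The residue classes modulo $p$ give a $W$-invariant partition. These events satisfy the local relations assumed in Lemma \ref{lem:hierarchy}.

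There are finitely many orbits of pairs of lines with different forms, so we may assume that such lines are compatible. Likewise the residue events are compatible with every line. The state at $v$ can be expressed without using any prescribed form. By (E1), it is therefore compatible with every line, and hence with every state. So the states and residues generate a Boolean algebra $\cC$ which is compatible with each line.

Fix two different lines with the same form, and let $\omega$ be an ultrafilter of $\cC$. For each line separately, extend $\omega$ to the algebra generated by $\cC$ and that line. This gives a configuration satisfying the hypotheses of Lemma \ref{lem:hierarchy}. One of our two lines is forced, so its value is constant on some state event in $\omega$. By compactness, there is a partition $e_1,\dots,e_n$ of $1$ in $\cC$ such that on each $e_i$ one of the two lines is constant.

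Let $a$ and $b$ be events of the two lines. Then $a\wedge e_i$ is compatible with $b\wedge e_i$, since one of them is $0$ or $e_i$. It is compatible with $b\wedge e_j$ for $j\neq i$ by (E2). By (E1), $a$ and $b$ are compatible.

So all the lines generate a Boolean algebra in $\cE$. An ultrafilter of it gives a locally legal configuration satisfying the hypotheses of Lemma \ref{lem:hierarchy}. By Lemmas \ref{lem:hierarchy} and \ref{lem:realize}, all its $r$-types occur in $\Omega$. Hence every Boolean expression that is empty in $\Omega$ vanishes in $\cE$.
\end{proof}

\subsection{The ring and the two groups}
Let $V=\bigoplus_k\bF_2[Q_k]$. Let $R$ be the algebra of operators on $V$ spanned by the $w1_U$, where $w\in W$ and $1_U$ is the coordinate projection for $U\in\cB$.

\begin{cor}\label{cor:ring}
The ring $R$ is finitely presented.
\end{cor}
\begin{proof}
Let $\widetilde R$ be the free product of the $\bF_2$-algebras $\bF_2[W]$ and $\cB_{r_0}$, modulo two finite sets of relations. The first makes the idempotents of the triples with $|a|\leq r_0$ extend to an equivariant map on all triples. Finitely many relations suffice, as there are finitely many orbits with finitely generated stabilizers. The second consists of $t1_{\Fix t}=1_{\Fix t}$ for $t\in T$.

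By Lemma \ref{lem:boolean}, $\widetilde R$ contains an equivariant image of $\cB$, so it is spanned by elements $w1_U$. By Lemma \ref{lem:types}(d), $w1_U=w'1_U$ in $\widetilde R$ whenever $w$ and $w'$ agree on $U$. Suppose that $\sum_w w1_{U_w}$ vanishes in $R$. Partition $\Omega$ so that each part lies inside or outside each $U_w$, and any two of these $w$ agree everywhere or nowhere on it. On each part the terms cancel in pairs, so the sum vanishes in $\widetilde R$.
\end{proof}

Let $N=N_1\sqcup N_2$, with $|N_1|=|N_2|=1000$. We call the elements of $N$ \emph{layers}, and $N_1,N_2$ its \emph{halves}. The ring $M_N(R)$ acts on $V^N$, which has basis $\Omega\times N$. We define
$$\Gamma=E_N(R)\leq\prod_k\GL(\bF_2[Q_k\times N])=K .$$

Let $D=D_1\sqcup D_2$ be a finite set. Call it \emph{ample} if $|D_1|,|D_2|\geq5$, and \emph{small} if moreover $|D_1|,|D_2|\leq10$. Let $M$ be the additive group of $D_1\times D_2$ matrices over $\bF_2$, viewed as the group of block upper unitriangular matrices in $\GL(\bF_2^D)$. Let $M^0\leq M$ consist of the matrices with entry sum zero. Put $\Sigma(D)=\Alt(D_1)\times\Alt(D_2)$, and define
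\begin{align*}
P_0(D)&=\Sym(D_1)\times\Sym(D_2),& P_0^+(D)&=\Sigma(D),\\
P_1(D)&=M\rtimes P_0(D),& P_1^+(D)&=M^0\rtimes\Sigma(D),\\
P_3(D)&=\GL(\bF_2^D),& P_3^+(D)&=P_3(D).
\end{align*}
Let $P_2$ and $P_2^+$ be the transposes of $P_1$ and $P_1^+$.

For ample $D$, the group $P_\tau^+(D)$ is perfect, and is normal of index at most $8$ in $P_\tau(D)$. It is generated by the commutators $[\sigma,g]$ with $\sigma\in\Sigma(D)$ and $g\in P^+_\tau(D)$. Also, $P_1^+$ and $P_2^+$ generate $P_3$. Indeed, the commutator of suitable two-entry matrices from $M^0$ and its transpose is an elementary matrix, and further commutators give all the others.

\begin{lem}\label{lem:small}
Let $D$ be ample and $P=P_\tau^+$.
\begin{enumerate}
\item[(a)] Homomorphisms from the groups $P(I)$, for small $I\subset D$, that are compatible with inclusions extend uniquely to $P(D)$.
\item[(b)] $H_2(P(D))$ is generated by the images of the $H_2(P(I))$, for small $I$.
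\end{enumerate}
\end{lem}
\begin{proof}
For (a), we use presentations in which every relation involves only a small set. For the alternating groups take Carmichael's presentation $u_i^3=(u_iu_j)^2=1$, where $u_i=(i\,\alpha\,\beta)$ and $i\neq j$ \cite[\S6.3]{CM}. For $P_3$ take the Steinberg presentation. For $M^0$ take the generators $e+e'$, where $e\neq e'$ are matrix units. They are commuting involutions, subject to $(e+e')+(e'+e'')=e+e''$. For the semidirect product add the conjugation relations between generators.

For (b), divide the universal central extension by the subgroup in question. The result splits uniquely over each small $P(I)$, so it splits by (a). Being perfect, it is the trivial extension.
\end{proof}

A \emph{block system} $\pi$ is a partition of $\Omega$ into rectangles of bounded size such that, for each $w$, the set of $z$ with $z$ and $wz$ in the same block lies in $\cB$. For large $r$, the points of a block have different $r$-types. Grouping blocks by the $r$-types of their points gives finitely many families, each of the form $\{w_1z,\dots,w_dz\}$, $z\in U$. Any point of a block may serve as its base point $z$. So the ring $R_\pi$ of elements of $R$ preserving every block is a directed union of finite products of matrix algebras over $\bF_2$.

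Lemma \ref{lem:types}(b) also gives the following fact.
\begin{enumerate}
\item[(B)] Given $w_1,\dots,w_d$, any $U\in\cB$ splits into finitely many parts in $\cB$, on each of which the smallest rectangles containing $z,w_1z,\dots,w_dz$ are pairwise disjoint. With the remaining points, they form a block system.
\end{enumerate}

The \emph{kind} of a rectangle $B$ is the largest $\tau$ such that $B$ meets $\Omega_\tau$. Let $P_\pi$ be the group of elements of $\GL_N(R_\pi)$ which act on each block $B$ of kind $\tau$ by an element of $P_\tau(B\times N)$. Define $P^+_\pi$ in the same way from $P_\tau^+$. If $\pi'$ refines $\pi$, then $P^+_{\pi'}\leq P^+_\pi$. We define
$$A=\langle P_\pi^+:\ \pi\text{ a block system}\rangle .$$
By the \emph{linear case} we mean the variant in which all blocks are given kind $3$. Then $P_\pi^+=\GL_N(R_\pi)=E_N(R_\pi)$. By (B), $R$ is spanned by the $R_\pi$, so these groups generate $\Gamma$. In particular, $A\leq\Gamma$.

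\subsection{A basic lemma on relations}
Reduction modulo $p^j$ folds the path $\bZ/p^k$, $k\geq j$, onto the path $\bZ/p^j$. The edges that map to loops divide it into segments, each of which is mapped bijectively. Let $\sX$ be the set of vertical cuts of the squares through these edges. Let $\sX'$ be the set of vertical cuts through the edges lying over a fixed middle edge of $\bZ/p^j$. Define horizontal cuts $\sY$ and $\sY'$ likewise.

An expression such as $\sX\sY$ denotes the block system obtained by making the indicated cuts. Squares $Q_k$ with $k<j$ are left uncut. The cuts in $\sX$ are at distance at least $(p^j-1)/2$ from those in $\sX'$ and from $\Omega_1$, and similarly for $\sY$.

\begin{lem}\label{lem:relations}
Let $H\to K$ be a homomorphism. Suppose that $H$ is generated by the images of homomorphisms $\phi_\pi:P_\pi^+\to H$ which lift the inclusions and are compatible with refinement. Then the kernel of $H\to K$ is finite. In the linear case it is trivial.
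\end{lem}
\begin{proof}
Call the elements $\phi_\pi(g)$ letters. A block on which $g$ is trivial may be replaced by its points. Letters carried by disjoint sets of blocks commute, since they lie in the image of a common $\phi_\pi$.

Consider a word in $n$ letters whose blocks have width less than $\rho$, and let $p^j>20n\rho$. Split its $i$-th letter into a near part, on the blocks within distance $2i\rho$ of $\sX$, and a far part. Each near part commutes with all later far parts. So the word equals
\begin{equation}\label{eq:split}
y''y',\qquad\begin{array}{l}\text{where no letter of $y''$ crosses $\sX$, and the letters}\\ \text{of $y'$ are close to $\sX$ and do not cross $\sX'$.}\end{array}
\end{equation}
Here and below, ``close'' means within a distance that does not depend on $j$. The same works in the opposite order, and for $\sY$.

Let $\omega$ be a word in the kernel, and let $j$ be large. Write $\omega=y_1y_2$, where the letters of $y_1$ are close to $\sY$ and do not cross $\sY'$, and those of $y_2$ do not cross $\sY$. The words $y_1^{-1}$ and $y_2$ define the same operator $f$. It preserves each of the horizontal strips cut out by $\sY$ and $\sY'$ together. The operators $f^{\pm1}$ move coordinates by at most some $\rho$ independent of $j$. Outside the linear case, blocks close to $\sY$ have kind $0$ or $1$. Then $f$ is block upper triangular, its two diagonal blocks are permutations, and its other entries are close to $\Omega_1$.

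\emph{We first correct $f$ so that it respects $\sX$.} Consider one strip and one cut of $\sX$. The space of the strip is the sum $E_-\oplus E_+$ of its parts on the two sides of the cut. Let $E_0$ be the span of the $\rho$ columns on either side of the cut, and let $E'_\pm$ be the rest of $E_\pm$. Then $E'_\pm\subset fE_\pm\subset E'_\pm\oplus E_0$. So $fE_\pm=E'_\pm\oplus L_\pm$, where $E_0=L_-\oplus L_+$. Since the strip is finite, $\dim L_\pm=\dim(E_\pm\cap E_0)$.

Choose an automorphism of $E_0$ carrying $L_\pm$ to $E_\pm\cap E_0$. Outside the linear case, we can take it to be a pair of permutations. We make both even by composing with transpositions on one side of the cut. The spaces $L_\pm$ depend only on the entries of $f$ near $E_0$, so the choice can be made to depend only on $Cp^j$-types, with $C$ independent of $\omega$ and $j$. Doing this for all strips and cuts gives a letter $h$, whose blocks have width $2\rho$ and cross neither $\sY$ nor $\sY'$. The words $hy_2$ and $hy_1^{-1}$ define the same operator $g$, and $g\in P_{\sX\sY\sY'}$.

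\emph{We next fix coset representatives.} Call an element of $P_\pi$ local if its matrix on each block is determined by the $Cp^j$-type of any point of the block. We take $C$ large enough, independently of $\omega$ and $j$, to cover $g$ and the operators $y'$ below. For $\pi=\sX\sY\sY'$, $\sX\sX'\sY$ and $\sX\sX'\sY'$, fix a representative of each coset of $P_\pi^+$ in $P_\pi$ that contains a local element.

The number of these cosets is bounded independently of $j$. Indeed, each block contributes a group of order at most $8$, and an uncut square, being of kind $3$, contributes nothing. Every other block contains a point lying over one of the four corners of $Q_j$, so Lemma \ref{lem:types}(c) applies. In the linear case the only coset is the trivial one, and we represent it by $1$.

\emph{Finally we cut vertically.} Apply \eqref{eq:split} to write $hy_2=y''y'$. The word $y''$ comes from $P^+_{\sX\sY}$ and $y'$ comes from $P^+_{\sX'\sY}$. The operator $y'=(y'')^{-1}g$ also respects $\sX$. Its letters are far from $\Omega_1$, so it lies in $P_{\sX\sX'\sY}$.

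Write $y'=y^+\theta$ and $g=g^+\eta$, where $y^+\in P^+_{\sX\sX'\sY}$, $g^+\in P^+_{\sX\sY\sY'}$, and $\theta,\eta$ are the fixed representatives. Then $\theta\in P^+_{\sX'\sY}$, and
$$hy_2=\phi_{\sX\sY}(y''y^+)\,\phi_{\sX'\sY}(\theta)=\phi_{\sX\sY\sY'}(g^+)\,\phi_{\sX\sY}(\eta\theta^{-1})\,\phi_{\sX'\sY}(\theta).$$
In the same way, for a representative $\theta'$,
$$hy_1^{-1}=\phi_{\sX\sY\sY'}(g^+)\,\phi_{\sX\sY'}(\eta\theta'^{-1})\,\phi_{\sX'\sY'}(\theta').$$
So $\omega=(hy_1^{-1})^{-1}hy_2$ depends only on $(\eta,\theta,\theta')$. One value of $j$ serves for any finite subset of the kernel. Hence the kernel has bounded size, and it is trivial in the linear case.
\end{proof}

\subsection{An amenable group of permutations}
Let $G$ be the group of permutations of $\Omega\times N$ which have the form $(z,i)\mapsto(wz,i')$ on each piece $U\times\{i\}$ of a finite partition with $U\in\cB$.

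\begin{lem}\label{lem:amenable}
The group $G$ is amenable.
\end{lem}
\begin{proof}
Fix a finite symmetric set $S\subset G$, on which the constants $C$ may depend, and fix $\delta>0$. Let $\pos:\Omega\times N\to\bR^2$ give the position in the grid. Put $b_s=s\pos-\pos$, where $(sf)(q)=f(s^{-1}q)$.

Let $V_i$ be the space of functions $\Omega\times N\to\bR^2$ that depend only on the layer, the parities of the two grid coordinates, and the $iC$-type. For suitable $C$ we have $b_s\in V_1$ and $sV_i\subset V_{i+1}$ for $s\in S$. By Lemma \ref{lem:realize}, $\dim V_i\leq Ci^2$.

Let $Y_k=(Q_1\sqcup\dots\sqcup Q_k)\times N$, and let $\|\cdot\|_k$ be the $L^2$-norm for the uniform probability measure on $Y_k$. Along a subsequence, these converge on $\bigcup V_i$ to an $S$-invariant seminorm $\|\cdot\|$. Let $E_i$ be $V_i$ modulo null vectors, and $\Pi_i$ the orthogonal projection onto $E_i$.

\emph{Step 1: an almost invariant random function.} Put $\Phi_n=\frac1n\sum_{i=n}^{2n-1}\Pi_i$. Since $\Pi_{i-1}\leq s\Pi_is^{-1}\leq\Pi_{i+1}$, the operator $s\Phi_ns^{-1}-\Phi_n$ lies between $\pm\frac1n(\Pi_{2n}-\Pi_{n-1})$. So it is supported on $E_{2n}\ominus E_{n-1}$, and its Hilbert--Schmidt norm is at most $C$. For $n=4,4^2,\dots,4^J$ these supports are orthogonal. The average $\Phi$ of the corresponding $\Phi_n$ is thus the identity on $E_1$, and satisfies
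$$\|s\Phi s^{-1}-\Phi\|_{HS}^2\leq C/J .$$

Let $Z$ be a standard Gaussian vector in a sufficiently large $E_i$, and put $\xi=\kappa\Phi Z$. The law of $b_s+\xi=\kappa\Phi(Z+b_s/\kappa)$ is within total variation $\|b_s\|/\kappa$ of the law of $\xi$. Also, $s\xi$ has the law of $\kappa s\Phi s^{-1}Z$, whose mean square distance from $\xi$ is at most $C\kappa^2/J$.

Choose first $\kappa$ and then $J$ large, and lift $\xi$ linearly to $V_i$. For each $s\in S$ there is then a coupling of two copies $\xi',\xi''$ of $\xi$ such that, for all large $k$ in our subsequence,
\begin{equation}\label{eq:coupling}
\Pr\big(\|b_s+s\xi'-\xi''\|_k>\delta\big)<\delta .
\end{equation}

\emph{Step 2: an almost invariant labelling.} Take such a $k$, and put $Y=Y_k$ and $n=\lfloor p^k/C_1\rfloor$. The constant $C_1$, chosen in Step 3, does not depend on $\delta$ or $k$. Then $|Y|\leq Cn^2$.

Let $\nu:Y\to\bR^2$ be independent of $\xi$, with independent coordinates of density $\cos^2(\pi t/2)$ on $[-1,1]$. The derivative of the square root of the joint density in any unit direction has $L^2$-norm $\pi/2$. So shifting $\nu$ by a vector $\eta$ changes its density by at most $\pi\|\eta\|_{\ell^2}$ in $L^1$. Consider the random labelling
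$$\vartheta=\pos+\xi+n\nu:\ Y\to\bR^2 .$$
We have $s\vartheta=\pos+(b_s+s\xi)+n\,s\nu$, and $s\nu$ has the law of $\nu$. By \eqref{eq:coupling} and the bound $|Y|^{1/2}/n\leq C$, the densities of $\vartheta$ and $s\vartheta$ differ by at most $C\delta$ in $L^1$. Since $\xi$ does not depend on $k$, for large $k$ the labelling lies with probability at least $1-\delta$ in
$$\cW=\{\vartheta:\|\vartheta-\pos\|_\infty\leq2n\}.$$

Restrict the density to $\cW$. Almost every labelling is injective, and $\langle S\rangle$ acts on labellings through a finite group preserving Lebesgue measure. So on some orbit of injective labellings we get a function $f\geq0$, $f\neq0$, supported in $\cW$, with
\begin{equation}\label{eq:reiter}
\sum_{s\in S}\|sf-f\|_1\leq C\delta\|f\|_1 .
\end{equation}
Both sides are additive over the components of the Schreier graph induced on $\cW$. We may therefore assume that $f$ is supported on one component.

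\emph{Step 3: lifting to $G$.} Let $s_1,\dots,s_l$ label a closed path in this component, and put $g_i=s_i\cdots s_1$. Each $g_i$ moves each point of $Y$ a distance at most $8n$, and $g_l$ is trivial on $Y$. For any given $C_2$, Lemma \ref{lem:realize} lets us choose $C_1$ so that every $C_2n$-type occurs in $Y$.

Given $(z,a)\in\Omega\times N$, take $(z',a)\in Y$ of the same $C_2n$-type. If $C_2$ is large, Lemma \ref{lem:types}(b) and induction on $i$ show that
$$g_i(z,a)=(w_iz,a_i),\qquad g_i(z',a)=(w_iz',a_i),$$
with the same $a_i$ and the same $w_i$ of length at most $8n$. As $g_l$ fixes $(z',a)$, it fixes $(z,a)$. Thus $g_l=1$.

The component is therefore isomorphic, as a labelled graph, to an induced subgraph of the Cayley graph of $\langle S\rangle$. So \eqref{eq:reiter} holds for a function on $\langle S\rangle$. Since $C$ does not depend on $\delta$, this is Reiter's condition.
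\end{proof}

\section{The group $A$ is finitely presented}
We shall construct the lifts required in Lemma \ref{lem:relations} from finitely many relations. Throughout, $\Sigma=\Sigma(N)$ and $P^+_\tau=P^+_\tau(N)$.

\subsection{A finitely presented cover}
Let $\cP$ be the group $P_\pi^+$ for the partition into points. Its elements are functions of $z$ with values in $P^+_\tau$, where $\tau$ is the kind of $z$. Fix $r=r_0$, and let $\cP_r$ be the finite perfect subgroup of functions of the $r$-type. It contains the following constant copies:
\begin{itemize}
\item $\chi_U:\Sigma\to\cP_r$, supported on $U\in\cB_r$; we write $\iota=\chi_\Omega$;
\item $\psi_\tau:P_\tau^+\to\cP_r$, supported on $\Omega_\tau$, for $\tau=1,2,3$.
\end{itemize}
The group $W^N$ acts on $V^N$, with one copy of $W$ in each layer. We identify $W$ with its diagonal. Let $A^\sharp=\langle\cP_r,W^N\rangle\leq K$.

Let $H$ be the free product $\cP_r*W^N$ modulo the following finitely many relations, all of which hold in $A^\sharp$.
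\begin{enumerate}
\item[(H1)] The copy of $W$ in layer $i$ commutes with the elements of $\cP_r$ that do not involve layer $i$.
\item[(H2)] $W$ commutes with $\iota(\Sigma)$. The maps $\chi_U$ for the triples $(\lambda,a,\gamma)$ with $|a|\leq r$ extend to a family indexed by all triples which is equivariant under conjugation by $W$.
\item[(H3)] $W_2$ commutes with $\psi_1(P_1^+)$, and $W_1$ commutes with $\psi_2(P_2^+)$.
\item[(H4)] Each $t\in T$, in each single layer, commutes with $\chi_{\Fix t}(\Sigma)$.
\end{enumerate}

For $I\subset N$, let $H_I$ be generated by $W^I$ and the elements of $\cP_r$ involving only layers in $I$. These subgroups are normalized by $W^N$, and $H_I$ commutes with $H_J$ if $I\cap J=\emptyset$. Let $H_0$ be the normal closure of $\cP_r$. It is perfect, and it is generated by the $W^N$-conjugates of $\cP_r$, hence by elements of the $H_J$ with $J$ small.

Put $\bar H=H/C_H(H_0)$, and use bars for images. By the three subgroups lemma, an element that centralizes a perfect subgroup modulo its centre centralizes it. So $\bar H_0$ has trivial centralizer in $\bar H$. This gives:
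\begin{enumerate}
\item[(S)] If, for every small $J$, an element lies in some $\bar H_I$ with $I\cap J=\emptyset$, then it is trivial.
\end{enumerate}

The image of $H_0$ in $A^\sharp$ contains $\cP$. Indeed, commutators of translates of $\cP_r$ give all the $\Sigma$-valued functions, and their commutators with the $\psi_\tau$ give the rest. Conjugating by $W^N$, we see that the image contains every factor of $K$. So its centralizer is trivial, and $H\to A^\sharp$ factors through $\bar H$.

\subsection{Events}
Let $P$ be one of the groups $P_\tau^+$, or $\Sigma\times\Sigma$ with $\Sigma$ embedded diagonally. Write $P(I)$ for its subgroup on the layers $I$. A homomorphism $\psi:P\to\bar H$ is \emph{admissible} if $\psi(P(I))\subset\bar H_I$ for all ample $I$, and
$$\iota(\sigma)\psi(g)\iota(\sigma)^{-1}=\psi(\sigma g\sigma^{-1})\qquad(\sigma\in\Sigma,\ g\in P).$$
An \emph{event} is an admissible homomorphism $\varphi:\Sigma\to\bar H$. Then $\varphi^c(\sigma)=\varphi(\sigma)^{-1}\iota(\sigma)$ is also an event, and its image commutes with that of $\varphi$. A \emph{partition} is a finite family of events with commuting images and product $\iota$. We say that two homomorphisms commute if their images do.

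\begin{lem}\label{lem:splitting}
Let $(\varphi_h)$ be a partition, and let $\psi:P\to\bar H$ be admissible. Suppose that $\psi(g)\varphi_h(\Sigma)\psi(g)^{-1}$ commutes with $\varphi_{h'}(\Sigma)$ for all $g$ and all $h\neq h'$. Then $\psi=\prod_h\psi^h$ for commuting admissible homomorphisms $\psi^h$, such that $\psi^h$ commutes with $\varphi_{h'}$ for $h'\neq h$. They are determined by
\begin{equation}\label{eq:formula}
\psi^h([\sigma,g])=[\varphi_h(\sigma),\psi(g)]\qquad(\sigma\in\Sigma,\ g\in P).
\end{equation}
\end{lem}
\begin{proof}
Let $K_h$ be generated by the $\psi(P)$-conjugates of $\varphi_h(\Sigma)$. These groups commute. Their product contains $\iota(\Sigma)$ and is normalized by $\psi(P)$, so it contains $[\iota(\Sigma),\psi(P)]=\psi(P)$. The direct product of the $K_h$ is a central extension of this product. So $\psi$ lifts uniquely to homomorphisms $\psi^h:\widetilde P\to K_h$, where $\widetilde P$ is the universal central extension.

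By uniqueness, conjugation by $\varphi_h(\sigma)$ acts on $\psi^h$ as $\sigma$ acts on $\widetilde P$. This gives \eqref{eq:formula} on $\widetilde P$. Let $\widetilde P(I)$ be the derived group of the preimage of $P(I)$. The commutators with $\sigma\in\Sigma(I)$ and $g$ over $P(I)$ generate a subgroup mapping onto $P(I)$, and so containing $\widetilde P(I)$. Hence $\psi^h(\widetilde P(I))\subset\bar H_I$.

By Lemma \ref{lem:small}(b), the kernel of $\widetilde P\to P$ is generated by central elements lying in groups $\widetilde P(I)$ with $I$ small. Such an element is fixed by $\Sigma$, so it lies in every $\widetilde P(\sigma I)$. By (S), it is killed by $\psi^h$.
\end{proof}

\begin{lem}\label{lem:exclusion}
Let $e$ be an event, and let $\psi,\psi'$ be admissible. If $\psi$ commutes with $e^c$ and $\psi'$ commutes with $e$, then $\psi$ commutes with $\psi'$.
\end{lem}
\begin{proof}
It suffices to consider $\psi(g)$ and $\psi'(g')$, where $g$ and $g'$ involve small sets of layers. Conjugation by $e(\sigma)$ fixes $\psi'(g')$ and sends $\psi(g)$ to $\psi(\sigma g\sigma^{-1})$. Choose $\sigma$ so that the two sets of layers become disjoint.
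\end{proof}

Call events $\varphi$ and $\chi$ \emph{compatible} if $\varphi(b)$ commutes with $\chi(b)$ for every $3$-cycle $b\in\Sigma$. Then $\varphi$ is also compatible with $\chi^c$. Note that the images of disjoint $3$-cycles under any two events commute.

\begin{lem}\label{lem:events}
The events form an event system. The meet is determined by $(\varphi\wedge\chi)([\sigma,\sigma'])=[\varphi(\sigma),\chi(\sigma')]$.
\end{lem}
\begin{proof}
\emph{Step 1. If $\chi$ is compatible with all members of a partition, then that partition and $(\chi,\chi^c)$ have a common refinement.}

We apply Lemma \ref{lem:splitting} to $\psi(g,g')=\chi(g)\chi^c(g')$. The events $\psi^h(\cdot,1)$ and $\psi^h(1,\cdot)$ then form the refinement, by \eqref{eq:formula}. To check the hypothesis, let $\varphi,\varphi'$ be different members of the partition. Everything attached to one half of $N$ commutes with everything attached to the other. So we work in one half, which we number $1,\dots,1000$.

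Call a sequence of pairs $q_a=(i_a,j_a)$ free if the $i_a$ are distinct and the $j_a$ are distinct. For a free triple, let $\langle q_1q_2q_3\rangle$ be the conjugate of $\varphi((123))$ by $\psi(g,g')$, where $g(a)=i_a$ and $g'(a)=j_a$ for $a=1,2,3$. This does not depend on the choice of $g$ and $g'$. For a free $5$-tuple, these elements are the images of the $3$-cycles under a homomorphism from $\Alt(5)$. Since $\chi((123))$ commutes with $\varphi((123))$,
\begin{equation}\label{eq:rotate}
\langle(i_1,j_1)(i_2,j_2)(i_3,j_3)\rangle=\langle(i_2,j_1)(i_3,j_2)(i_1,j_3)\rangle .
\end{equation}

Let $Z$ be the centralizer of $\varphi'((123))$. We must show that it contains every $\langle q_1q_2q_3\rangle$. It contains $\varphi(\Sigma)$ and $\psi(L\times L)$, where $L=\langle(123)\rangle\times\Alt\{4,\dots,1000\}$. Call $q$ good if $\langle q\,q'q''\rangle\in Z$ for all free triples in which the entries of $q'$ and $q''$ exceed $3$. By $L\times L$-invariance, it is enough to test one such triple for one $q$ in each of the four orbits.

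The pairs $(1,1)$ and $(4,4)$ are good, since $\varphi(\Sigma)\subset Z$. By \eqref{eq:rotate},
$$\langle(4,1)(5,4)(1,5)\rangle=\langle(1,1)(4,4)(5,5)\rangle\in Z .$$
Also $\langle(5,4)(6,6)(7,7)\rangle\in Z$. These two elements generate the image of $\Alt(5)$ for the free $5$-tuple involved. So $(4,1)$ and $(1,5)$ are good, and hence all pairs are good. Finally, extend any free triple to a free $5$-tuple by $q',q''$ with entries exceeding $3$. The three elements $\langle q_a\,q'q''\rangle\in Z$ generate a group containing $\langle q_1q_2q_3\rangle$.

This proves Step 1. It follows that compatible events have a meet given by the stated formula. It also follows that, for compatible events, $\chi(\sigma)$ commutes with $\varphi(\sigma')$ whenever $\sigma$ commutes with $\sigma'$.

\emph{Step 2. If $\varphi,\varphi',\chi$ are pairwise compatible, then $\theta=\varphi\wedge\varphi'$ is compatible with $\chi$.}

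Let $b_1,b_2$ be disjoint $3$-cycles in the same half, and let $\sigma\in\Sigma$ interchange them by conjugation. Then $\chi(b_1b_2)$ commutes with $\varphi(\sigma)$ and with $\varphi'(b_1)$. So it commutes with $\theta([\sigma,b_1])=\theta(b_2b_1^{-1})$. Therefore
$$[\chi(b_1),\theta(b_1)^{-1}]=[\chi(b_2),\theta(b_2)]^{-1}.$$
We may choose $b_2$ to avoid any small set. So the left side is trivial, by (S).

The products of members of a partition form a Boolean algebra of pairwise compatible events. Hence (E1) follows from Steps 1 and 2 by induction. Axiom (E2) follows from Lemma \ref{lem:exclusion}.
\end{proof}

The group $W$ acts on events by conjugation. By (H2) and Lemma \ref{lem:boolean}, the events $\chi_U$, $U\in\cB_r$, extend to an equivariant Boolean homomorphism $U\mapsto\chi_U$ on all of $\cB$. We put $\psi_{0,U}=\chi_U$.

\subsection{Lifting the group $\cP$}
For $U\in\cB$ with $U\subset\Omega_\tau$, there is a constant copy of $P_\tau^+$ in $\cP$ supported on $U$. We lift these copies first to $\bar H$, and then to a quotient of $H$ by a finite subgroup.

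\begin{lem}\label{lem:pointwise}
The map $\cP_r\to\bar H$ extends to a homomorphism $\cP\to\bar H$ lifting the inclusion. Its restrictions $\psi_{\tau,U}$ to the constant copies are admissible, and:
\begin{enumerate}
\item[(O1)] the copy of $W$ in layer $i$ commutes with $\psi_{\tau,U}(g)$ if $g$ does not involve layer $i$;
\item[(O2)] conjugation by $w$ takes $\psi_{\tau,U}$ to $\psi_{\tau,wU}$, for $w\in W$ if $\tau=0$, for $w\in W_2$ if $\tau=1$, and for $w\in W_1$ if $\tau=2$;
\item[(O3)] if $w$ fixes $U$ pointwise, then $w$, in any single layer, commutes with $\psi_{\tau,U}$.
\end{enumerate}
\end{lem}
\begin{proof}
\emph{The sides.} We treat $\Omega_1$; the side $\Omega_2$ is symmetric. We claim:
\begin{equation}\label{eq:central}
\begin{array}{l}\text{if $S\leq\Sigma$ is perfect and commutes with $\mu\in M^0$,}\\ \text{then $\chi_U(S)$ commutes with $\psi_1(\mu)$ for all $U\in\cB$.}\end{array}
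\end{equation}
Since $S$ is perfect, the sets $U$ for which this holds form a Boolean algebra. It contains $\cB_r$, and it is $W_2$-invariant by (H3). By Lemma \ref{lem:exclusion} it contains the sets disjoint from $\Omega_1$. For $\lambda\neq x$, each line $(\lambda,a)$ is a $W_2$-translate of one with $|a|\leq2p$. On $\Omega_1\cap Q_k$, the value $c(x+a)$ depends only on $\min(k,j)$, where $p^j>|a|$. By Lemma \ref{lem:types}(a), this is determined by the lines with $\lambda=y$. So the algebra is all of $\cB$, which proves \eqref{eq:central}.

We check the hypothesis of Lemma \ref{lem:splitting} for $\psi_1$ and any finite partition of $\Omega$ in $\cB$. Write $X^\mu$ for the conjugate of $X$ by $\psi_1(\mu)$. We need $\chi_U(\Sigma)^\mu$ to commute with $\chi_{U'}(\Sigma)$, for disjoint $U,U'$ and $\mu\in M^0$. Let $S=\Alt(I)$ and $S'=\Alt(I')$, where $I$ and $I'$ have five elements and each lies in one half.

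Suppose first that both lie in the same half, say $N_1$, and that $|I\cap I'|\leq1$. Every column is the sum of a vector constant on $I$ and a vector constant on $I'$. Correcting parities in a row outside $I\cup I'$, we get $\mu=\mu_1+\mu_2$ in $M^0$, where $\mu_1$ commutes with $S$ and $\mu_2$ with $S'$. By \eqref{eq:central}, $\chi_U(S)^\mu=\chi_U(S)^{\mu_2}$ commutes with $\chi_{U'}(S')^{\mu_2}=\chi_{U'}(S')$. For fixed $S'$, these groups $S$ generate $\Alt(N_1)$. This settles the case of two factors in the same half.

Suppose next that $I\subset N_2$ and $I'\subset N_1$; the opposite case is the same. Embed $S'$ in $\Alt(N_2)$ so that the points of $I$ lie in five different regular orbits. Let $S''\leq\Sigma$ be the graph of this embedding. Take the part of $\mu$ in the columns $I$, and let $\mu_2\in M^0$ be the sum of its sixty $S''$-conjugates. Then $\mu_2$ commutes with $S''$. Also $\mu-\mu_2$ vanishes in the columns $I$, so it commutes with $S$. As before, $\chi_U(S)^\mu$ commutes with $\chi_{U'}(S'')$. It commutes with $\chi_{U'}(\Alt(N_2))$ by the first case, and hence with $\chi_{U'}(S')$.

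So Lemma \ref{lem:splitting} defines $\psi_{1,U}$ for $U\subset\Omega_1$. By \eqref{eq:formula}, it does not depend on the partition, is multiplicative over disjoint unions, and restricts to $\chi_U$ on $\Sigma$. For $U\in\cB_r$ it agrees with the map from $\cP_r$.

\emph{The corner.} For a finite partition $(U_h)$ of $\Omega$, let $K_h$ be generated by the images of $\chi_{U_h}$, $\psi_{1,U_h\cap\Omega_3}$ and $\psi_{2,U_h\cap\Omega_3}$. By Lemma \ref{lem:exclusion}, the groups $K_h$ commute. Their product contains $\psi_3(P_3)$, since $P_1^+$ and $P_2^+$ generate $P_3$. So Lemma \ref{lem:splitting} applies to $\psi_3$, and defines $\psi_{3,U}$ for $U\subset\Omega_3$. By \eqref{eq:formula}, it extends $\psi_{1,U}$ and $\psi_{2,U}$.

By Lemma \ref{lem:exclusion}, $\psi_{\tau,U}$ and $\psi_{\tau',U'}$ commute for disjoint $U$ and $U'$. So we have a homomorphism on $\cP$. It lifts the inclusion, since it is built from $\cP_r$ by translations and by \eqref{eq:formula}.

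Property (O1) follows from admissibility, and (O2) from (H3) and \eqref{eq:formula}. For (O3), Lemma \ref{lem:types}(d) reduces us to the case where $w$ is conjugate to an element of $T$. Then $w$ in layer $i$ commutes with $\chi_{\Fix w}(\Sigma)$, by (H4). It also commutes with $\psi_{\tau,U}(P^+_\tau(N\setminus\{i\}))$. These two groups generate a group containing $\psi_{\tau,U}(P_\tau^+)$.
\end{proof}

\begin{lem}\label{lem:schur}
There is a finite central subgroup $Z_0\leq H_0$ of $H$, with trivial image in $A^\sharp$, such that $\cP_r\to H/Z_0$ extends to a homomorphism $\cP\to H_0/Z_0$ which lifts the inclusion and satisfies (O1)--(O3).
\end{lem}
\begin{proof}
The map $H_0\to\bar H_0$ is a central extension. So each $\psi_{\tau,U}$ lifts uniquely to a map from the universal central extension of $P_\tau^+$ to $H_0$. By uniqueness and perfectness, lifts for disjoint sets commute, the lifts are multiplicative in $U$, and (O1)--(O3) persist. Let
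$$\varepsilon_{\tau,U}:H_2(P_\tau^+)\to Z(H_0)$$
be their restrictions, and let $Z_0$ be generated by all their images. It remains to show that $Z_0$ is central in $H$ and finite.

By Lemma \ref{lem:small}(b), the image of $\varepsilon_{\tau,U}$ is generated by elements coming from a small set $I$ of layers. Conjugating by $\iota(\Sigma)$, we can make $I$ avoid any given layer. So these elements commute with $W^N$, by (O1), and $Z_0$ is central. Hence $\varepsilon_{\tau,U}$ is invariant under the translations of $U$ allowed in (O2).

We have $\varepsilon_{3,U}=1$, since $H_2(P_3)=0$. If $U$ is a point, translate it to an origin. There $\psi_{\tau,U}$ factors through $P_3$, so $\varepsilon_{\tau,U}=1$. The same then holds for every finite $U$.

Now let $U\subset\Omega_\tau$ lie in $\cB$, and let $j$ be large. Discard the squares with $k<j$, split $U$ into residue classes modulo $p^j$, and translate each part into the zero class. This can be done by allowed translations of length $O(p^j)$. The resulting sets lie in $\cB_{Cp^j}$, with $C$ independent of $U$. By Lemma \ref{lem:types}(c), they are unions of sets from a family of bounded size that depends only on $j$ and $\tau$. So every finitely generated subgroup of $Z_0$ lies in a product of boundedly many images of the finite groups $H_2(P_\tau^+)$. Hence $Z_0$ is finite.
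\end{proof}

\subsection{Lifting the block groups}
We now work in $H/Z_0$, keeping the notation $\psi_{\tau,U}$ and $\chi_U$.

A \emph{tower} $f$ of kind $\tau$ consists of a base $U\in\cB$ with $U\subset\Omega_\tau$, a finite set $D=D_1\sqcup D_2$, and maps
$$f_d:U\to\Omega\times N,\qquad f_d(z)=(w_dz,i_d)\qquad(d\in D),$$
with disjoint images, where $i_d\in N_a$ for $d\in D_a$. It defines an action of $P_\tau^+(D)$ on $V^N$. To \emph{reparametrize} $f$ is to replace $U$ by $wU$ and each $f_d$ by $f_dw^{-1}$, with $w$ as in (O2).

If the layers $i_d$ are distinct, we call the tower \emph{flat}. We then lift its action by restricting $\psi_{\tau,U}$ to these layers and conjugating by $(w_d)\in W^N$. By (O1)--(O3), this lift depends only on the maps $f_d$, and it is unchanged by reparametrization. In particular we have flat $3$-cycles $\langle f_1f_2f_3\rangle$, for which we take kind $0$. We denote the map $z\mapsto(z,\alpha)$ simply by $\alpha$.

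\begin{lem}\label{lem:towers}
For each tower with $D$ ample, the action of $P_\tau^+(D)$ has a lift $\phi_f$ to $H_0/Z_0$, agreeing with the above for flat towers. These lifts are compatible with restriction to ample subsets of $D$, with the inclusions among the groups $P_\tau^+$, and with reparametrization. They are multiplicative under splitting the base, and they commute for towers with disjoint images.
\end{lem}
\begin{proof}
By Lemma \ref{lem:small}(a), it is enough to treat small $D$. We first show:
\begin{equation}\label{eq:disjoint}
\begin{array}{l}\text{a flat $3$-cycle commutes with the lift of any flat tower}\\ \text{with at most twenty maps whose image is disjoint from its own.}\end{array}
\end{equation}
Conjugating by $W^N$, we may assume that the tower has all $w_d=1$. The $3$-cycle $\langle f_1f_2f_3\rangle$ lies in the group generated by the $\langle f_a\,\alpha\,\beta\rangle$, where $\alpha,\beta$ are two unused layers. Reparametrize $\langle f_a\,\alpha\,\beta\rangle$ so that $f_a$ is an inclusion, and then conjugate by $W^{\{\alpha,\beta\}}$ to make the other two maps inclusions. This conjugation does not change the tower, by (O1). Both elements now come from $\cP$ and have disjoint supports, so they commute.

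Given a small tower $f$, choose distinct unused layers $\alpha_d,\beta_d$ in the half of $d$. The flat $3$-cycles $c_d=\langle\alpha_d\,f_d\,\beta_d\rangle$ commute, by \eqref{eq:disjoint}. Let $c$ be their product, and let $\psi_\alpha$ be the restriction of $\psi_{\tau,U}$ to the layers $\alpha_d$. Define
$$\phi_f=c\,\psi_\alpha\,c^{-1}.$$

Let $\alpha_d^*,\beta_d^*$ be a second choice, disjoint from the first, and put $e_d=\langle\alpha_d\,\alpha_d^*\,\beta_d^*\rangle$. The product of the $e_d$ conjugates $\psi_\alpha$ to $\psi_{\alpha^*}$. The element $c_d^{-1}c_d^*e_d$ lies in the flat group $\Alt(5)$ on $f_d,\alpha_d,\beta_d,\alpha_d^*,\beta_d^*$, and it fixes $\alpha_d$. So it is a product of flat $3$-cycles avoiding $\alpha_d$, and it commutes with $\psi_\alpha$ by \eqref{eq:disjoint}. These groups $\Alt(5)$ commute for different $d$. Hence the two choices give the same $\phi_f$. Any two choices can be compared through a third.

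Compatibility with subsets of $D$, with the inclusions of groups and with splitting the base follows from the formula and \eqref{eq:disjoint}. So does commutation for disjoint towers, if we choose disjoint sets of unused layers.

For reparametrization, conjugate by $w$ in the layers $\alpha_d$ and $\beta_d$. This turns the construction for $f$ into the construction for the reparametrized tower. It does not change $\phi_f$, by (O1), since $\phi_f$ can be computed using other layers. Finally, for a flat tower, conjugation by $(w_d)$ reduces the asserted agreement to an identity in $\cP$.
\end{proof}

\begin{cor}\label{cor:A}
The group $A$ is finitely presented.
\end{cor}
\begin{proof}
Let $\pi$ be a block system. In each block of kind $\tau$, choose the base point in $\Omega_\tau$. Then $P_\pi^+$ is a directed union of finite products of groups of disjoint towers. Lemma \ref{lem:towers} gives a lift $\phi_\pi:P_\pi^+\to H_0/Z_0$.

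Consider a subrectangle of kind $\tau'$ in a block. The base points of both lie in $\Omega_{\tau'}$, so they coincide or differ by an allowed reparametrization. Hence the $\phi_\pi$ do not depend on the choice of base points, and they are compatible with refinement. The group $H_0/Z_0$ is generated by lifts of flat towers. By (B), each of these lies in a product of images of maps $\phi_\pi$.

It follows that $H_0$ maps onto $A$, and that its kernel is finite by Lemma \ref{lem:relations}. The group $H/H_0$ is a quotient of $W^N$, so all its subgroups are finitely generated. Thus the kernel of $H\to A^\sharp$ is finitely generated, and $A^\sharp$ is finitely presented.

The quotient $A^\sharp/A$ is generated by the elements $t\in T$ in single layers. The product of the copies of $t$ in two layers of the same half lies in $P_\pi^+$, where $\pi$ is the partition into $t$-orbits. So $A^\sharp/A$ is generated by eight involutions. They commute, since we may place any two of them in different layers. Thus $A$ has finite index in $A^\sharp$.
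\end{proof}

\section{Amenable and Kazhdan groups with one completion -- proof of Theorem \ref{thm:main}}
We begin with $\Gamma$. By Corollary \ref{cor:ring}, the ring $R$ is finitely presented. So $\Gamma=E_N(R)$ has property (T), and $\St_N(R)$ is finitely presented. For each block system $\pi$, the map $\St_N(R_\pi)\to\GL_N(R_\pi)$ is an isomorphism. This gives lifts $\GL_N(R_\pi)\to\St_N(R)$ which are compatible with refinement. They generate $\St_N(R)$, because the $R_\pi$ span $R$. By the linear case of Lemma \ref{lem:relations}, $\St_N(R)\cong\Gamma$. With Corollary \ref{cor:A}, this proves (1).

Next we show that $A$ is amenable. Let $J$ be the ideal of $M_N(R)$ consisting of the operators whose non-zero entries lie within a bounded distance of $\Omega_3$. Any finite subset of $J$ lies in $M_N(R_{\sX\sY})$ for large $j$, and so generates a finite algebra. Hence $A\cap(1+J)$ is locally finite.

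Let $J_1$ consist of the operators from the layers $N_2$ to the layers $N_1$ that are supported within a bounded distance of $\Omega_1$. Let $J_2$ consist of those from $N_1$ to $N_2$ supported within a bounded distance of $\Omega_2$. Then $J_1^2=J_2^2=0$ and $J_1J_2+J_2J_1\subset J$. So the image of $1+J_1+J_2$ modulo $J$ is an abelian group. It is normalized by the subgroup $G_0\leq G$ preserving the two halves.

Modulo $J$, each $P_\pi^+$ lies in $(1+J_1+J_2)G_0$, since $J$ absorbs the blocks of kind $3$. The group $G_0$ is amenable by Lemma \ref{lem:amenable}. So $A/(A\cap(1+J))$ embeds in an abelian-by-amenable group, and $A$ is amenable. This proves (2).

Finally, let $\Delta$ be $A$ or $\Gamma$; for $\Gamma$ we use the linear case. A whole square $Q_k$ is a rectangle of kind $3$, so $\Delta$ contains every factor of $K$. Thus $\Delta$ is dense in $K$, and for every $j$
$$\Delta=\prod_{k<j}\SL_{2000p^{2k}}(\bF_2)\times\Delta_j,$$
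where $\Delta_j$ is the projection of $\Delta$ to the squares with $k\geq j$. It remains to show that a homomorphism $\alpha$ from $\Delta$ to a finite group kills some $\Delta_j$.

Fix a finite generating set of $\Delta$, and let $j$ be large. Applying \eqref{eq:split} in both directions, we write each generator as a product of elements of the groups $P^+_\pi$ with $\pi=\sX\sY$, $\sX'\sY$, $\sX\sY'$, $\sX'\sY'$. So $\Delta_j$ is generated by the parts of these four groups on the squares with $k\geq j$. There every block $B$ has at least $(p^j-1)^2/4$ points.

These parts are therefore generated by copies of groups $P_\tau^+(B\times N)$. Each of them is normally generated by two alternating groups of degree $1000|B|$. For large $j$, these simple groups are larger than the image of $\alpha$, so $\alpha$ kills them. Hence $\alpha(\Delta_j)=1$, and $\widehat\Delta=K$. This proves (3). The inclusion $A\leq\Gamma$ is proper, because an infinite amenable group does not have property (T). The proof of Theorem \ref{thm:main} is complete. \qed

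\subsection{Remarks}
Different primes $p$ give different groups $K$, so there are infinitely many such pairs with pairwise non-isomorphic completions. Every open subgroup of $K$ has finite abelianization. Hence $A$ is an infinite, finitely presented, residually finite amenable group with no finite-index subgroup mapping onto $\bZ$. We have not determined whether $A$ and $\Gamma$ have finiteness properties beyond finite presentability.

\end{document}
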